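\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\a{\alpha}\def\l{\lambda}\def\L{\Lambda}\def\e{\varepsilon}\def\ka{\kappa}
\def\la{\langle}\def\ra{\rangle}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\TT{\mathbb T}\def\PP{\mathbb P}\def\EE{\mathbb E}
\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cK{\mathcal K}
\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cV{\mathcal V}
\def\fm{\mathfrak h}

\begin{document}
\title{The sharp band edge of weakly disordered Anderson models above the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Anderson models on $\ZZ^d$ with dispersion $|k|^\a$ and $d>2\a$, such as the standard model in $d\ge5$ and chains with power-law hopping. We prove that weak disorder blurs the band edge only on an exponentially small energy scale, and we find the exact exponential rate. Above this scale the integrated density of states follows the law of the clean crystal, and below it there is a plateau created by rare potential wells. The same rate marks a sharp transition from an extended to a localized ground state in finite volume.
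\end{abstract}

\section{Introduction}

In a perfect crystal the states near a band edge are long waves, and the integrated density of states vanishes there like a power of the energy. An arbitrarily weak random potential enlarges the spectrum, and near the new bottom one finds only a Lifshitz tail of rare states. For small coupling $\l$, the bulk of the states begins at a different energy, the renormalized band edge. We ask how well defined this energy is.

Let the dispersion law be $|k|^\a$. A wave of length $R$ has kinetic energy $R^{-\a}$ and feels an averaged potential of size $\l R^{-d/2}$. If $d<2\a$, the potential wins for large $R$, and the edge is expected to be smeared over a power of $\l$. For $d>2\a$ the physics literature predicts a different picture \cite{Su,RM,SGR}. The edge should be shifted but remain almost sharp, its states should be extended, and rare wells should add an exponentially small, nearly constant tail. This leads to the \emph{problem solved here}:
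\begin{quote}
\emph{Does such an edge exist, exactly how sharp is it, and up to which volume does the ground state remain extended?}
\end{quote}
All three answers are governed by the probability $e^{-(I+o(1))\ka}$ of the cheapest well that binds a state. Here $\ka$ is an explicit negative power of $\l$ and $I$ is a variational constant. The ground state is extended in volumes below $e^{I\ka}$ and localized in volumes above it, on the exponential scale. The clean power law holds until the integrated density of states has dropped to $e^{-(I+o(1))\ka}$, and there it stops.

Let us describe the closest rigorous results. Klopp \cite{Kl} proved a Lifshitz-type bound and localization up to a distance $\l^{1+\eta}$ below the edge of the averaged operator. For $d=3$, Elgart \cite{El}, completing an argument of Spencer, came within $\l^{4-\e}$ of the edge given by second order perturbation theory. Merkl and W\"uthrich \cite{MW1,MW2} studied weak Poisson potentials in exponentially large boxes. They found a variational formula for the leading term of the ground state energy, and showed that this term has a phase transition precisely when $d\ge4$. Our constant $I$ and Lemma~\ref{l:wells} are of the same nature as their formula. The leading term, however, leaves an error that is exponentially larger than the gaps between the low free eigenvalues, so it decides neither the shape of the ground state nor the width of the edge. In the critical dimension $d=4$, the Green function for white noise in exponentially large volumes was analysed perturbatively by Gabriel and Rosati \cite{GR}, and by Deng and Shen \cite{DS} when the constant in the exponent is small. To our knowledge, the picture predicted for $d>2\a$ has not been proved before, even without sharp constants.

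Our starting point is the method of Borisov, Hoecker-Escuti and Veseli\'c \cite{BHV} for locating the true bottom of the spectrum. They use the ground state of a periodicity cell twice. Multiplied by a cutoff, it gives an upper bound. Built into the decoupling of the cells, as in \cite{Me}, it gives a lower bound. Their cell is fixed, so perturbation theory applies. We use the ground state of a \emph{random and exponentially large} cell in the same two ways. No expansion is available for it, and we argue by continuity in the coupling constant. While the ground state stays between two positive constants, dividing by it gives a uniformly elliptic operator, as in \cite{KS}. Nash's method \cite{Na} and concentration of measure \cite{Ta} then pin down its local averages. A blow-up argument improves the two constants, unless a well of critical cost is present.

The main features of the results are the following.
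\begin{itemize}
\item The energy resolution is exponentially small in a power of $1/\l$.
\item The upper and lower bounds match, including the constant in the exponent.
\item Gaussian and all bounded distributions are allowed, among them Bernoulli.
\item Power-law hopping is allowed, so there are examples in every dimension.
\end{itemize}

\section{Model and main results}

Let $0<\a\le2$ and $d>2\a$. In $\ell^2(\ZZ^d)$ we consider
\[
H:=H_0+\l\omega,\qquad (H_0f)(x):=\sum_{y\in\ZZ^d}J(x-y)\big(f(x)-f(y)\big).
\]
For $\a=2$, $J$ is the indicator of $\{|x|=1\}$. For $\a<2$ we let $J(0)=0$ and $J(x)=\mathrm{const}\,|x|^{-d-\a}$. The constant is chosen so that $h(k):=\sum_xJ(x)(1-\cos k\cdot x)$ satisfies $h(k)/|k|^\a\to1$ as $k\to0$. In both cases
\begin{equation}\label{hop}
h(k)\asymp|k|^\a\ \text{ on }[-\pi,\pi]^d,\qquad \sum_xJ(x)\min\{1,|x|^2R^{-2}\}\le CR^{-\a}\quad(R>0).
\end{equation}
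The $\omega_x$ are independent and identically distributed, with mean $0$ and variance $1$. We assume one of two alternatives. Each comes with a length $r$ (the size of the relevant wells), a speed $\ka$, and an operator $\cA$ in $L^2(X)$.
\begin{itemize}
\item[(G)] $\omega_0$ is Gaussian. Then $r:=1$, $\ka:=\l^{-2}$, $X:=\ZZ^d$, $\cA:=H_0$.
\item[(B)] $\omega_0$ is bounded. Then $r:=\l^{-1/\a}$, $\ka:=\l^{-d/\a}$, $X:=\RR^d$, $\cA:=(-\Delta)^{\a/2}$.
\end{itemize}
In both cases $\ka=\l^{-2}r^{d-2\a}$. Let $\Phi(u):=\sup_t(tu-\log\EE e^{t\omega_0})$. The cost of a potential $U$ on $X$ and the critical cost are
\[
\cS(U):=\int_X\Phi(U),\qquad I:=\inf\{\cS(U):\ U\in L^\infty(X),\ \inf\sigma(\cA+U)<0\}.
\]
We shall see that $0<I<\infty$.

We identify functions on $\TT_L:=(\ZZ/L\ZZ)^d$ with periodic functions on $\ZZ^d$, and write $\la f\ra$ for the mean over $\TT_L$. Let $V$ be the periodic extension of $\l\omega$ from $\{0,\dots,L-1\}^d$, and let $H_L:=H_0+V$ in $\ell^2(\TT_L)$. Its eigenvalues are $E_1<E_2\le\dots$, and $\psi>0$ is its ground state, normalized by $\la\psi\ra=1$. By $0=\nu_1<\nu_2\le\dots$ we denote the numbers $|2\pi n|^\a$, $n\in\ZZ^d$, with multiplicity.

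\begin{theorem}\label{t:1}
There is a non-random energy
\begin{equation}\label{exp}
E_*=E_*(\l)=-g_0\l^2+O(\l^3),\qquad g_0:=\int_{[-\pi,\pi]^d}\frac{dk}{(2\pi)^dh(k)},
\end{equation}
with the following properties. Let $\l\to0$ and $\ka^{-1}\log L^d\to a\in(0,\infty)$.
\begin{itemize}
\item[(i)] If $a<I$, there are constants $\L,C$ such that, with probability tending to one,
\[
\L^{-1}\le\psi\le\L\ \text{ on }\TT_L,\qquad |E_1-E_*|\le CL^{-\a}.
\]
Moreover, $\la(\psi-1)^2\ra\to0$ and $L^\a(E_j-E_1)\to\nu_j$ in probability, for each $j$.
\item[(ii)] If $a>I$, there is $c>0$ such that for each $\e>0$ the following holds with probability tending to one: $E_1\le-cr^{-\a}$, and some set of at most $L^\e$ sites carries at least the fraction $1-\e$ of $\|\psi\|_2^2$.
\end{itemize}
\end{theorem}

Our second result concerns infinite volume. Let $N(E):=\EE(\delta_0,\mathbf 1_{(-\infty,E]}(H)\delta_0)$ be the integrated density of states, and let $c_d$ be the volume of the unit ball divided by $(2\pi)^d$. For $\l=0$ one has $N(\delta)\sim c_d\delta^{d/\a}$ as $\delta\downarrow0$.

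\begin{theorem}\label{t:2}
For each $\e\in(0,I)$ there are $\delta_0,\l_0>0$ such that for $0<\l\le\l_0$
\begin{align}
\Big|\frac{N(E_*+\delta)}{c_d\,\delta^{d/\a}}-1\Big|&\le\e&&\text{if}\quad e^{-\frac\a d(I-\e)\ka}\le\delta\le\delta_0r^{-\a},\label{vh}\\
\Big|\frac{\log N(E_*+\delta)}{\ka}+I\Big|&\le\e&&\text{if}\quad -\delta_0r^{-\a}\le\delta\le e^{-\frac\a dI\ka}.\label{pl}
\end{align}
\end{theorem}

Thus the edge has width $\exp(-(\a I/d+o(1))\ka)$. By \eqref{vh}, $N$ determines $E_*$ to this accuracy, and by \eqref{pl} no other choice of $E_*$ extends the power law to a smaller exponential scale.

\begin{corollary}\label{c:1}
Let $\a=2$, $d\ge5$, and let $\omega_0$ have a bounded, compactly supported density. There is $c>0$ such that for small $\l$ the spectrum of $H$ below $E_*-\exp(-c\l^{-d/2})$ is almost surely pure point, with exponentially decaying eigenfunctions.
\end{corollary}

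\begin{remark}
We do not prove the existence of extended states in infinite volume. Nor do we treat $d=2\a$, or the critical behaviour at a finite disorder strength discussed in \cite{SGR}. For $d<2\a$, wells of width $R\to\infty$ and depth $CR^{-\a}$ show that $I=0$.
\end{remark}

\section{Examples}

For Gaussian disorder $\cS(U)=\frac12\|U\|_2^2$, and the Cauchy--Schwarz inequality gives
\[
I=\frac12\Big(\inf_{f\ne0}\frac{(f,H_0f)}{\|f\|_4^2}\Big)^2.
\]
Hence $N(E_*)=\exp(-(I+o(1))\l^{-2})$. This confirms, for the integrated density of states, the exponential law predicted in \cite[(1.6)]{SGR}, and identifies its constant with a discrete Sobolev constant.

For the standard Anderson model in $d\ge5$ with uniform or Bernoulli disorder, the edge is sharper still: its width is $\exp(-(2I/d+o(1))\l^{-d/2})$. The constant $I$ depends on the whole distribution through $\Phi$.

For hopping $|x|^{-s}$ our condition reads $d<s<\min\{3d/2,d+2\}$. In $d=1,2$ this is the range in which extended band edge states were predicted in \cite{RM}. Theorem~\ref{t:1} shows that the ground state is indeed extended up to the volume $e^{(I-o(1))\ka}$, and that this fails in exponentially larger volumes.

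\section{Potential wells and their cost}

All functions are real. Constants $C,c>0$ do not depend on $\l$ and $L$, but may depend on parameters fixed earlier. Let $P_t:=e^{-tH_0}$, $\cP_t:=e^{-t\cA}$, $\cG:=\int_0^\infty\cP_t\,dt$ and $\cE(f):=\|\cA^{1/2}f\|_2^2$. Both semigroups are convolutions with probability densities. By Fourier transform and interpolation,
\begin{equation}\label{pq}
\|\cP_t\|_{p\to q}\le Ct^{-\frac d\a(\frac1p-\frac1q)},\qquad1\le p\le q\le\infty.
\end{equation}
The function $\Phi$ is convex, $\Phi(0)=0$ and $\Phi(u)\ge cu^2$. In case (B) it is infinite outside a bounded interval. So $\cK_b:=\{U:\cS(U)\le b\}$ is bounded in $L^2\cap L^\infty$, and for $U\in\cK_b$
\begin{equation}\label{kato}
\big\|\cP_t|U|\big\|_\infty\le\min\{\|U\|_\infty,\,C\sqrt b\,t^{-\frac d{2\a}}\},\qquad\int|U|f^2\le\big\|\cG|U|\big\|_\infty\,\cE(f).
\end{equation}
The second bound is the Schur test for $|U|^{1/2}\cG|U|^{1/2}$. Since $d>2\a$, the number $\Gamma_b:=\sup_{\cK_b}\|\cG|U|\|_\infty$ is finite and tends to $0$ with $b$. Hence $I>0$. A sufficiently wide well of small fixed depth shows that $I<\infty$. We let $M$ be a bound for $|\omega_0|$ in case (B), and $M:=\sqrt{2I}$ in case (G).

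\begin{lemma}\label{l:sub}
Let $b<I$. There is $C_b$ such that if $U\in\cK_b$, $\Psi\in L^\infty(X)$ and $\Psi=1-\cG(U\Psi)$, then $\|\Psi\|_\infty\le C_b$.
\end{lemma}

\begin{proof}
In case (G), $\cS(sU)=s^2\cS(U)$. In case (B), the potential $U(s^{-1/\a}\cdot)$ has cost $s^{d/\a}\cS(U)$, and adding it to $\cA$ gives an operator unitarily equivalent to $s^{-1}(\cA+sU)$. So in both cases $\cA+sU\ge0$ for some $s=s(b)>1$, that is, $\cA+U\ge(1-s^{-1})\cA$.

Let $\cT f:=-\cG(Uf)$, and fix an integer $n$ with $\frac12-\frac1{2n}>\frac\a d$. By H\"older's inequality and \eqref{pq}, $\cT$ is bounded on $L^\infty$, and from $L^p\cap L^\infty$ to $L^q\cap L^\infty$ if $p\ge2$ and $\frac1q=\frac1p+\frac1{2n}$. Hence $\cT^n:L^\infty\to L^2\cap L^\infty$ is bounded, uniformly in $U\in\cK_b$. Put $w:=\cT^{n+1}\Psi\in L^2\cap L^\infty$. Then
\[
\Psi=\sum_{j=0}^n\cT^j1+w,\qquad(\cA+U)w=F:=-U\cT^n1,\qquad\|F\|_1+\|F\|_\infty\le C.
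\]
Therefore $(1-s^{-1})\cE(w)\le(F,w)\le(F,\cG F)^{1/2}\cE(w)^{1/2}$, and $\cE(w)\le C$. The same Cauchy--Schwarz inequality, with the kernel of $\cP_t$ in place of $F$, gives $\|\cP_tw\|_\infty\le C_t$. Finally $\|w-\cP_tw\|_\infty\le t\|F-Uw\|_\infty$, and a small fixed $t$ yields $\|w\|_\infty\le C$.
\end{proof}

For $f$ on $\ZZ^d$ let $\tilde f(x):=f(\lfloor rx\rfloor)$, $x\in X$. For fixed $\tau>0$ and $1\le p\le\infty$,
\begin{equation}\label{llt}
\big\|(P_{\tau r^\a}f)^\sim-\cP_\tau\tilde f\big\|_p\le o(1)\|\tilde f\|_p\qquad(\l\to0),
\end{equation}
uniformly in $f$. This is trivial in case (G). In case (B) it is the local limit theorem: the rescaled kernels converge uniformly by Fourier inversion and \eqref{hop}, and so in $L^1$ by Scheff\'e's lemma.

We call $r^\a\tilde V$ the \emph{profile} of a potential $V$. Let $q_1,q_2,\dots$ enumerate the sites in case (G) and the dyadic cubes in case (B), and put
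\[
D(U,U'):=\sum_j2^{-j}\min\Big\{1,\Big|\int_{q_j}(U-U')\Big|\Big\}.
\]
On bounded subsets of $L^\infty$ this metric gives the weak$^*$ topology, and $\cK_b$ is compact. By the theorems of Cram\'er and Dawson--G\"artner \cite[Thms.~2.2.30, 4.6.1]{DZ}, the profile $U_\l$ of $\l\omega$ satisfies a large deviation principle with speed $\ka$ and rate $\cS$. Thus for $\eta>0$ and $U\in\cK_b$
\begin{equation}\label{ldp}
\PP\big(D(U_\l,\cK_b)\ge\eta\big)\le e^{-(b-o(1))\ka},\qquad\PP\big(D(U_\l,U)<\eta\big)\ge e^{-(b+o(1))\ka}.
\end{equation}
Let $m(b):=\inf_{U\in\cK_b}\inf\sigma(\cA+U)$. For a cube $Q$ let $\mu(Q)$ be the lowest eigenvalue of the restriction $H_Q$ of $H$ to $\ell^2(Q)$.

\begin{lemma}\label{l:wells}
The function $m$ is negative and strictly decreasing on $(I,\infty)$. Let $b,\gamma>0$, and let $Q$ have side $\lceil Kr\rceil$, with $K$ fixed and large enough. Then
\[
\PP\big(r^\a\mu(Q)\le m(b)+\gamma\big)\ge e^{-(b+o(1))\ka},\qquad\PP\big(r^\a\mu(Q)\le m(b)-\gamma\big)\le e^{-(b-o(1))\ka}.
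\]
\end{lemma}

\begin{proof}
Negativity follows from the definition of $I$. Let $I<b<b'$, $U\in\cK_b$, $\|f\|_2=1$ and $\cE(f)+\int Uf^2\le m(b)/2$. By \eqref{kato}, both $-\int Uf^2$ and $\cE(f)$ are at least $c(b)>0$. In case (G) multiply $U$ by $(b'/b)^{1/2}$. In case (B) dilate $U$ and $f$ by $(b'/b)^{1/d}$, keeping $f$ normalized. The energy drops by at least $c(b,b')>0$, so $m(b')<m(b)$.

Center $Q$ at $0$. For the first bound choose $U\in\cK_b$ and a normalized, compactly supported $f$, smooth in case (B), with $\cE(f)+\int Uf^2<m(b)+\gamma$. The Rayleigh quotient of $r^\a H$ at $f(\cdot/r)$ is $\cE(f)+\int U_\l f^2+o(1)$. Now apply \eqref{ldp}.

For the second bound, by \eqref{ldp} and compactness it suffices to show that $\liminf r^\a\mu(Q)\ge m(b)$ whenever $\l\to0$ and the profiles converge to some $U\in\cK_b$. Let $u$ be the ground states of $H_Q$, with $\|\tilde u\|_2=1$. We may assume that $r^{\a-d}(u,H_0u)$ converges to a finite limit $T$. We have
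\[
\|u-P_tu\|_2^2\le(u,(1-P_t)u)\le t\,(u,H_0u).
\]
Together with \eqref{llt} and the compactness of $\cP_\tau$ on functions supported in a fixed cube, this shows that $\tilde u\to f$ in $L^2$ along a subsequence, and that $(f,(1-\cP_\tau)f)\le\tau T$. Hence $\cE(f)\le T$, and $r^\a\mu(Q)\to T+\int Uf^2\ge m(b)$.
\end{proof}

\section{Ground states of periodic realizations}

Any potential $V$ on $\TT_L$ has a ground state $\psi>0$ with $\la\psi\ra=1$. The operator $A_\psi:=\psi(H_0+V-E_1)\psi$ has the quadratic form
\begin{equation}\label{gsr}
\fm_\psi(f)=\frac12\sum_{x\in\TT_L}\sum_{y\in\ZZ^d}J(x-y)\psi(x)\psi(y)\big(f(x)-f(y)\big)^2.
\end{equation}
Let $\cV_\L$ be the set of potentials on $\TT_L$ with $\L^{-1}\le\psi\le\L$. The first lemma shows how these bounds improve themselves.

\begin{lemma}\label{l:blow}
Let $b<I$. There is $\L$ such that for every large $\tau$ there is $\eta_1>0$ with the following property. If $\l\le\eta_1$, $V\in\cV_\L$ and
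\[
\|V\|_\infty\le Mr^{-\a},\qquad D(r^\a\tilde V,\cK_b)\le\eta_1,\qquad|(P_{\tau r^\a}\psi)(0)-1|\le\tfrac14,
\]
then $2/\L\le\psi(0)\le\L/2$.
\end{lemma}

\begin{proof}
Fix $\L>\max\{3C_b,4e^{\Gamma_b}\}$. Suppose that there are counterexamples with $\eta_1\to0$. Along a subsequence the profiles converge weakly$^*$ to some $U\in\cK_b$, and $r^\a E_1\to\beta\in[-M,M]$. We have $H_0\psi=(E_1-V)\psi$ and, by concavity, $H_0\log\psi\ge E_1-V$. Hence
\[
\psi=P_t\psi+\int_0^tP_s\big((E_1-V)\psi\big)ds,\qquad\log\psi\ge P_t\log\psi+\int_0^tP_s(E_1-V)\,ds.
\]
By the identity and \eqref{llt}, $\|\tilde\psi-\cP_t\tilde\psi\|_\infty\le2M\L t+o(1)$ for each $t>0$. The functions $\cP_t\tilde\psi$ are equicontinuous. So along a further subsequence $\tilde\psi\to\Psi$ locally uniformly, with $\L^{-1}\le\Psi\le\L$. Rescaling time and using dominated convergence, we get for all $t>0$
\begin{equation}\label{duh}
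\Psi=\cP_t\Psi+\int_0^t\cP_s\big((\beta-U)\Psi\big)ds,\qquad\log\Psi\ge\cP_t\log\Psi+\int_0^t\cP_s(\beta-U)\,ds.
\end{equation}
Let $t\to\infty$. The terms with $U$ stay bounded by \eqref{kato}, so $\beta=0$, and $\cP_t\Psi$ converges uniformly to $\Psi+\cG(U\Psi)$. The limit is a constant $z$, since the $L^1$-distance between two fixed translates of the kernel of $\cP_t$ tends to zero. Again by \eqref{kato},
\[
|z-(\cP_\tau\Psi)(0)|\le C\L\tau^{1-\frac d{2\a}}\le\tfrac14
\]
for large $\tau$. Thus $\frac12\le z\le\frac32$, and Lemma~\ref{l:sub} gives $\Psi\le\frac32C_b<\L/2$.

Each $\cP_s|U|$ is a convolution of two $L^2$-functions, so $\cG|U|$ vanishes at infinity. Hence $\Psi\to z$ at infinity, and $\cP_t\log\Psi\to\log z$. The inequality in \eqref{duh} now gives $\Psi\ge\frac12e^{-\Gamma_b}>2/\L$. This contradicts the choice of the sequence.
\end{proof}

\begin{lemma}\label{l:pair}
Let $V\in\cV_\L$, $1\le R\le L$, and let $\rho$ be a function on $\TT_L$ with $\|\rho\|_1\le1$, $\|\rho\|_2\le CR^{-d/2}$. There are weights $w_x\ge0$, depending only on $V$ and $\rho$, with $\|w\|_2\le C_\L R^{\a-d/2}$, such that for every $V'\in\cV_\L$
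\[
|(\rho,\psi-\psi')|\le\sum_xw_x|V(x)-V'(x)|,\qquad|E_1-E_1'|\le\L^4\la|V-V'|\ra.
\]
\end{lemma}

\begin{proof}
The two eigenvalue equations give
\begin{equation}\label{wr}
A_\psi(\psi'/\psi)=\psi\psi'\,(V-V'+E_1'-E_1).
\end{equation}
The left side has mean zero, which proves the second claim.

Let $\xi:=(\rho-L^{-d}(\rho,\psi))\psi$. Then $\la\xi\ra=0$, $\|\xi\|_1\le C$, $\|\xi\|_2\le CR^{-d/2}$, and $(\xi,\psi'/\psi)=(\rho,\psi'-\psi)$. For $f$ of mean zero, splitting the Fourier series at $|k|=s$ gives Nash's inequality
\[
\|f\|_2^2\le Cs^d\|f\|_1^2+Cs^{-\a}\fm_1(f),\qquad s>0.
\]
By \eqref{gsr}, $\fm_\psi\ge\L^{-2}\fm_1$, and $e^{-tA_\psi}$ preserves the mean and contracts $\ell^1$. Hence $y(t):=\|e^{-tA_\psi}\xi\|_2^2$ satisfies $y'\le-cy^{1+\a/d}$, so $y(t)\le C\min\{R^{-d},t^{-d/\a}\}$. As $d>2\a$, the function $u:=\int_0^\infty e^{-tA_\psi}\xi\,dt$ satisfies $A_\psi u=\xi$ and $\|u\|_2\le CR^{\a-d/2}$. Pairing \eqref{wr} with $u$ proves the first claim with $w_x:=\L^2|u(x)|+\L^6\la|u|\ra$.
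\end{proof}

From now on $V$ is the random potential of $H_L$.

\begin{lemma}\label{l:conc}
Let $Z:\cV_\L\to\RR$ be continuous. Suppose that each $W\in\cV_\L$ admits weights $w\ge0$ with $\|w\|_2\le v$ and $Z(W)-Z(W')\le\sum_xw_x|W(x)-W'(x)|$ for all $W'\in\cV_\L$. If $z$ is a median of $Z(V)$ conditioned on $V\in\cV_\L$, then
\[
\PP\big(V\in\cV_\L,\ |Z(V)-z|\ge t\big)\le2\exp\big(-ct^2/(\l v)^2\big),\qquad t>0.
\]
The same bound holds with $sV$, $0\le s\le1$, in place of $V$.
\end{lemma}

\begin{proof}
Two events satisfy $\PP(A)\PP(B)\le e^{-u^2/4}$ if every $\omega\in B$ has distance at least $u$ from $A$. In case (G) this holds for the Euclidean distance \cite{Le}. For any product measure it holds for the convex distance $\sup_{\|w\|_2\le1}\inf_{\omega'\in A}\sum_{x:\,\omega_x\ne\omega'_x}|w_x|$, see \cite[Thm.~4.1.1]{Ta}. Let $A$ and $B$ be the parts of $\{V\in\cV_\L\}$ where $Z\le z$ and $Z\ge z+t$. Our assumption gives $u\ge ct/(\l v)$, and $\PP(B)^2\le\PP(A)\PP(B)$. For the lower tail use the parts where $Z\le z-t$ and $Z\ge z$.
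\end{proof}

Let $e_L$ be a median of $E_1$. Given $\L$ and $\eta$, we call $H_L$ \emph{flat} if
\[
\L^{-1}\le\psi\le\L,\qquad\la(\psi-1)^2\ra\le\eta,\qquad|E_1-e_L|\le L^{-\a}.
\]

\begin{lemma}\label{l:flat}
For each $b\in(0,I)$ there is $\L$, and for each $\eta>0$ there is $K$, such that for small $\l$
\[
\PP(H_L\text{ is not flat})\le\tfrac14L^de^{-b\ka}\qquad\text{whenever}\quad Kr\le L\le e^{b\ka/d}.
\]
\end{lemma}

\begin{proof}
Fix $b'\in(b,I)$, and take $\L,\tau,\eta_1$ from Lemma~\ref{l:blow} applied to $b'$. Let $t:=\tau r^\a$ and $K^\a\ge\tau$. Denote by $\psi_s$ the ground state for $sV$. Consider three events:
\begin{itemize}
\item[(a)] $\|V\|_\infty\le Mr^{-\a}$;
\item[(b)] the profile of every translate of $V$ lies within $\eta_1$ of $\cK_{b'}$;
\item[(c)] $\|P_t\psi_s-1\|_\infty\le\frac14$ for every $s\in[0,1]\cap L^{-d}\ZZ$ with $sV\in\cV_\L$.
\end{itemize}
Event (a) fails with probability at most $2L^de^{-I\ka}$. For large $K$, periodization from a cube centered at $0$ moves a profile by less than $\eta_1/2$. So by \eqref{ldp}, (b) fails with probability at most $L^de^{-(b'-o(1))\ka}$.

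For (c) let $Z_x:=(P_t\psi_s)(x)$. The kernel of $P_t$ on $\TT_L$ has $\ell^2$-norm at most $Ct^{-d/2\a}$. By Lemma~\ref{l:pair} with $R=t^{1/\a}$, Lemma~\ref{l:conc} applies with $(\l v)^2=C\tau^{2-d/\a}/\ka$. All $Z_x$ have the same conditional median $z$, and their mean over $x$ is $1$. So if all of them are within $\frac18$ of $z$, they are within $\frac14$ of $1$. Thus (c) fails with probability at most $4L^{2d}\exp(-c\tau^{d/\a-2}\ka)$. We choose $\tau$ so large that this is at most $e^{-I\ka}$.

We claim that (a)--(c) imply $V\in\cV_\L$. Otherwise, since $\psi_0=1$, there is a first $s_0\le1$ at which $\psi_{s_0}$ takes one of the values $\L^{\pm1}$. Take $s\in L^{-d}\ZZ$ with $0\le s_0-s<L^{-d}$. Then $sV,s_0V\in\cV_\L$. As $s\cK_{b'}\subset\cK_{b'}$, Lemma~\ref{l:blow} applies to all translates of $sV$ and gives $2/\L\le\psi_s\le\L/2$. But Lemma~\ref{l:pair} with $R=1$ gives $\|\psi_s-\psi_{s_0}\|_\infty\le CL^{-d}\|V\|_2\le CL^{-d/2}$. For large $K$ this is a contradiction. Hence $\PP(V\notin\cV_\L)\le\frac18L^de^{-b\ka}\le\frac18$.

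Next apply Lemma~\ref{l:conc} to $\psi(0)$, with $v=C$. Its conditional mean is $1$, so
\begin{equation}\label{var}
\EE\big[(\psi(0)-1)^2\,\big|\,V\in\cV_\L\big]\le C\l^2.
\end{equation}
In particular $\la|\psi-1|\ra$ has conditional median $O(\l)$. Both $\la|\psi-1|\ra$ and $L^\a E_1$ satisfy the assumption of Lemma~\ref{l:conc} with $v=CL^{\a-d/2}$; for the former take $\rho=L^{-d}\operatorname{sign}(\psi-1)$ in Lemma~\ref{l:pair}. Here $(\l v)^2\le CK^{2\a-d}/\ka$. So for large $K$, outside a further event of probability $e^{-I\ka}$, we have $\la(\psi-1)^2\ra\le\L\la|\psi-1|\ra\le\eta$, and $E_1$ lies in a fixed interval of length $L^{-\a}$. This interval has probability above $\frac12$, so it contains $e_L$.
\end{proof}

\section{Position of the band edge: Proof of Theorem~\ref{t:1}}

We use two consequences of \eqref{hop}.
\begin{itemize}
\item[(H1)] Hopping over distances at least $\theta L$ has norm at most $C(\theta L)^{-\a}$. So if $f$ is supported in a cube of side at most $(1-\theta)L$, the forms of $H_0$ on $\ZZ^d$ and on $\TT_L$ differ at $f$ by at most $C(\theta L)^{-\a}\|f\|_2^2$.
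\item[(H2)] Let $\sum_j\chi_j^2=1$ on $\ZZ^d$ or on $\TT_L$, where the $\chi_j$ are $C/R$-Lipschitz and have bounded overlap. Then the IMS formula holds:
\[
\sum_j(\chi_jf,H_0\chi_jf)-(f,H_0f)=\frac12\sum_{x,y,j}J(x-y)\big(\chi_j(x)-\chi_j(y)\big)^2f(x)f(y)\le CR^{-\a}\|f\|_2^2.
\]
\end{itemize}

\emph{Definition of $E_*$.} Let $L\le L'\le2L$ lie in the range of Lemma~\ref{l:flat}, and let $Q$ be a cube of side $\lfloor L/2\rfloor$ in both periodicity cells. By (H1), $\mu(Q)\ge E_1-CL^{-\a}$. Let $\chi$ be a $C/L$-Lipschitz cutoff supported in $Q$ and equal to $1$ on its middle half. By \eqref{gsr} and \eqref{hop}, $\fm_\psi(\chi)\le CL^{-\a}\|\psi\|_2^2$. If $H_L$ is flat with a small $\eta=\eta(d)$, then $\|\chi\psi\|_2\ge c\|\psi\|_2$. The trial function $\chi\psi$ then gives $|\mu(Q)-e_L|\le CL^{-\a}$, with $C$ independent of $\L$. The same holds for $L'$. Both operators are flat with positive probability, so $|e_L-e_{L'}|\le CL^{-\a}$.

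Summing over dyadic scales, we obtain for each $b<I$ and small $\l$
\begin{equation}\label{cau}
|e_L-e_{L'}|\le C_1L^{-\a},\qquad K_1r\le L\le L'\le e^{b\ka/d}.
\end{equation}
Here $C_1$ is independent of $b$. So is $K_1$, because for $L^d\le e^{I\ka/2}$ we can use Lemma~\ref{l:flat} with $I/2$ in place of $b$. Let $L_*\le e^{I\ka/d}$ be the largest integer such that the inequality in \eqref{cau} holds for all $K_1r\le L\le L'\le L_*$, and set $E_*:=e_{L_*}$. From now on we take $K\ge K_1$. Then, in the range of Lemma~\ref{l:flat},
\begin{equation}\label{edge}
|e_L-E_*|\le C_1L^{-\a},\qquad\text{and}\qquad|E_1-E_*|\le(C_1+1)L^{-\a}\ \text{ if $H_L$ is flat.}
\end{equation}

\emph{Proof of \eqref{exp}.} Take $b=I/2$ and $L=\lfloor e^{I\ka/4d}\rfloor$. Let $W$ solve $H_0W=V-\la V\ra$, $\la W\ra=0$. Then
\[
E_1=\la V\psi\ra=\la V\ra+\la W(E_1-V)\psi\ra.
\]
The convolution kernel of $V\mapsto W$ has squared $\ell^2$-norm $L^{-d}\sum_{k\ne0}h(k)^{-2}\le C$, and its value at $0$ is $g_0+O(L^{-c})$. Hence $\EE W(0)^4\le C\l^4$ and $\EE\la VW\ra=\l^2(g_0+O(L^{-c}))$, while $\la V\ra$ and $\la VW\ra$ have variance $O(L^{-d})$. By Markov's inequality and \eqref{var}, with probability above $\frac12$,
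\[
|\la V\ra|+|\la VW\ra-g_0\l^2|\le\l^3,\qquad\la V^4+W^4\ra\le C\l^4,\qquad\la(\psi-1)^2\ra\le C\l^2.
\]
On this event $E_1(1+O(\l))=-g_0\l^2+O(\l^3)$. This gives \eqref{exp} for $e_L$, and so for $E_*$.

\medskip
\emph{Proof of (i).} By Lemma~\ref{l:flat} with $b\in(a,I)$ and arbitrary $\eta$, and by \eqref{edge}, only the following statement remains to be shown.

\begin{lemma}\label{l:spec}
Fix $\L$ and $j$. If $V\in\cV_\L$, $L\to\infty$ and $\eta:=\la(\psi-1)^2\ra\to0$, then $L^\a(E_j-E_1)\to\nu_j$.
\end{lemma}

\begin{proof}
The numbers $E_j-E_1$ are the min-max values of $\fm_\psi(f)/\|\psi f\|_2^2$. If $|g|\le C$ and $g$ is $C/L$-Lipschitz, then $\sum_yJ(x-y)(g(x)-g(y))^2\le CL^{-\a}$ for all $x$. The Cauchy--Schwarz inequality gives, for any $f$,
\begin{equation}\label{hom}
|\fm_\psi(f,g)-\fm_1(f,g)|^2\le C\eta L^{d-\a}\fm_1(f),\qquad\|(\psi-1)g\|_2^2\le C\eta L^d.
\end{equation}
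Using the first $j$ eigenfunctions of $H_0$ as trial functions, we get $\limsup L^\a(E_j-E_1)\le\nu_j$.

Conversely, choose $f$ with $\|f\|_2^2=L^d$, orthogonal to the first $j-1$ eigenfunctions of $H_0$, such that $\psi f$ is a combination of the first $j$ eigenfunctions of $H_L$. Then $\fm_1(f)\le CL^{d-\a}$. Let $g$ be the part of $f$ with frequencies $|k|\le B/L$, so that $\|f-g\|_2^2\le CB^{-\a}L^d$. For fixed $B$, \eqref{hom} gives
\[
\fm_\psi(f)\ge2\fm_\psi(f,g)-\fm_\psi(g)=\fm_1(g)-o(L^{d-\a})\ge L^{-\a}\big(\nu_j\|g\|_2^2-o(L^d)\big)
\]
and $\|\psi f\|_2\le\|g\|_2+\L\|f-g\|_2+o(L^{d/2})$. It remains to let $B\to\infty$.
\end{proof}

\emph{Proof of (ii).} Choose $I<b<b'<a$ with $a-b<\e a/d$ and $b\ge(I+a)/2$. Put $\gamma:=(m(b)-m(b'))/4>0$. Take $\chi_j$ as in (H2), supported in cubes $Q_j\subset\TT_L$ of side $\lceil Kr\rceil$. Let $\mu_j\ge E_1$ be the lowest eigenvalue of $H_L$ restricted to $Q_j$. By (H1), it has the law of $\mu(Q)$ up to an error $O(L^{-\a})$.

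There are $e^{(a-o(1))\ka}$ disjoint cubes among the $Q_j$. By Lemma~\ref{l:wells} and independence, $r^\a E_1\le m(b')+\gamma\le m((I+a)/2)<0$ with probability tending to one. Call $Q_j$ deep if $r^\a\mu_j\le m(b)-\gamma$. By the same lemma, the expected total volume of the deep cubes is at most $e^{(a-b+o(1))\ka}=o(L^\e)$. For all other cubes $\mu_j-E_1\ge2\gamma r^{-\a}$, and (H2) gives
\[
\sum_j(\mu_j-E_1)\|\chi_j\psi\|_2^2\le C(Kr)^{-\a}\|\psi\|_2^2.
\]
So the fraction of $\|\psi\|_2^2$ outside the deep cubes is at most $CK^{-\a}/\gamma$, which is below $\e$ for large $K$. Theorem~\ref{t:1} is proved.

\begin{proof}[Proof of Corollary~\ref{c:1}]
Let $s=1/5$, $Q=[-R,R]^d$, and $G(y):=(H_Q-E)^{-1}(0,y)$ for $|y|_\infty=R$. We use two facts from \cite{ASFH} (Theorem~1.2 and the accompanying a priori bound; see also \cite[Sect.~2.2]{El}). First, $\EE|G(y)|^{2s}\le C\l^{-2s}$. Second, if $C\l^{-2s}R^{3(d-1)}\max_y\EE|G(y)|^s\le\frac12$ for all $E$ in an interval, then the asserted localization holds there.

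Put $\delta:=e^{-c\ka}$, $R:=\lceil\delta^{-2}\rceil$ and $L:=8R$. By Lemma~\ref{l:flat} and \eqref{edge}, $\mu(Q)\ge E_*-\delta/2$ except with probability $L^de^{-I\ka/2}$. For $E\le E_*-\delta$, the Combes--Thomas estimate and the Cauchy--Schwarz inequality give
\[
\EE|G(y)|^s\le\big(C\delta^{-1}e^{-\delta R/C}\big)^s+C\l^{-s}L^{d/2}e^{-I\ka/4}.
\]
The criterion is therefore met if $c$ and $\l$ are small.
\end{proof}

\section{Upper bound on $N$: Proof of Theorem~\ref{t:2}, first part}

Let $n(A,E)$ be the number of eigenvalues of $A$ up to $E$. At its continuity points, $N(E)$ is the limit of $|Q|^{-1}\EE\,n(H_Q,E)$ over growing cubes.

Put $b:=I-\e/2$ and take $\L$ from Lemma~\ref{l:flat}. We then choose, in this order, $\theta$ small, $B$ large, $\eta$ small, $K$ large, and $\delta_0,\l_0$ small. Constants $C_\theta$ do not depend on $B$. For $\delta$ as in \eqref{vh} set
\[
L:=\lceil(B/\delta)^{1/\a}\rceil.
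\]
Then $Kr\le L\le e^{b\ka/d}$, $B\le\delta L^\a\le B+1$, and $H_L$ is flat with probability at least $1-\theta$.

Take $\chi_j$ as in (H2), supported in cubes of side $(1-\theta)L$ whose centers form a grid of spacing $(1-2\theta)L$. The map $f\mapsto(\chi_jf)_j$ is an isometry. By (H1), on each support we may replace $H$ by a copy of $H_L$, built from a surrounding cube of side $L$. The min-max principle yields
\begin{equation}\label{up}
N(E_*+\delta)\le\big((1-2\theta)L\big)^{-d}\,\EE\,n\big(H_L,E_*+(B+C_\theta)L^{-\a}\big).
\end{equation}
If $H_L$ is flat, then by \eqref{edge} and Lemma~\ref{l:spec} the count on the right is at most
\[
\#\{j:\nu_j\le B+C_\theta+C_1+2\}\le(1+\theta)c_dB^{d/\a}\le(1+\theta)c_d\,\delta^{d/\a}L^d.
\]

For operators that are not flat, the trivial bound $L^d$ on the count would lose the sharp constant. We pass to smaller tori instead. For $Kr\le R\le e^{b\ka/d}$ let
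\[
y_R:=R^{-d}\,\EE\big[n(H_R,E_*+2BR^{-\a});\ H_R\text{ is not flat}\big].
\]
If $R\le\ka^3$, Lemma~\ref{l:flat} gives $y_R\le\ka^{3d}e^{-b\ka}$. Otherwise put $R':=\lceil R/\ka\rceil\ge\ka^2\ge Kr$. The argument for \eqref{up}, carried out on $\TT_R$, shows that for every configuration
\[
n(H_R,E_*+2BR^{-\a})\le\sum_jn\big(H^{(j)}_{R'},E_*+2B(R')^{-\a}\big).
\]
The sum runs over at most $C(R/R')^d$ copies of $H_{R'}$, and we used that $2BR^{-\a}+C(R')^{-\a}\le2B(R')^{-\a}$ for large $B$. A flat copy contributes at most a constant. Therefore
\[
y_R\le C(R')^{-d}\,\PP(H_R\text{ is not flat})+Cy_{R'}\le C\ka^de^{-b\ka}+Cy_{R'}.
\]
The recursion ends after $O(\ka/\log\ka)$ steps. Hence $y_L\le e^{-(b-o(1))\ka}\le\theta\delta^{d/\a}$.

Inserting both contributions in \eqref{up} gives the upper bound in \eqref{vh}. The upper bound in \eqref{pl} follows by monotonicity of $N$, if we apply what was just proved with $\e/2$ in place of $\e$ at the smallest admissible $\delta$.

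\section{Lower bound on $N$: Proof of Theorem~\ref{t:2}, second part}

We keep the parameters of the previous section. By Weyl's law \cite{BG}, the Dirichlet realization of $(-\Delta)^{\a/2}$ in a cube of volume $v$ has $(1+o(1))c_dvt^{d/\a}$ eigenvalues below $t\to\infty$. So for large $B$ there is a finite-dimensional space $\mathcal F\subset C_c^\infty((0,1-\theta)^d)$ with
\[
\dim\mathcal F\ge(1-C\theta)c_dB^{d/\a},\qquad\|(-\Delta)^{\a/4}g\|_2^2\le(1-\theta)B\|g\|_2^2\quad\text{for }g\in\mathcal F.
\]
As $L\to\infty$, the Rayleigh quotient of $L^\a H_0$ at $g(\cdot/L)$ tends to that of $(-\Delta)^{\a/2}$ at $g$, uniformly on $\mathcal F$. If $H_L$ is flat, then (H1), \eqref{gsr}, \eqref{edge} and \eqref{hom} show that the functions $u:=\psi\,g(\cdot/L)$ satisfy
\[
(u,Hu)\le\Big(E_*+\big((1-\theta)B+C_\theta\big)L^{-\a}\Big)\|u\|_2^2.
\]
Tile $\ZZ^d$ by cells of side $L$, and place these trial functions in every cell whose periodic operator is flat. Supports in different cells are at distance at least $\theta L$, so by (H1) the coupling between them has norm at most $C_\theta L^{-\a}$. For large $B$, the form of $H$ on the span of all trial functions is thus below $E_*+BL^{-\a}\le E_*+\delta$. By the min-max principle,
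\[
N(E_*+\delta)\ge(1-\theta)L^{-d}\dim\mathcal F\ge(1-C\theta)c_d\,\delta^{d/\a}.
\]
This is the lower bound in \eqref{vh}.

Finally, let $\gamma:=-m(I+\e/2)/4>0$. By Lemma~\ref{l:wells}, a cube of side $Cr$ satisfies $\mu(Q)\le-3\gamma r^{-\a}$ with probability at least $e^{-(I+\e/2+o(1))\ka}$. Place such cubes on a grid of spacing $\lceil C'r\rceil$, with $C'$ so large that the coupling between them has norm below $\gamma r^{-\a}$. Using their ground states as trial functions, we get
\[
N(-2\gamma r^{-\a})\ge cr^{-d}e^{-(I+\e/2+o(1))\ka}\ge e^{-(I+\e)\ka}.
\]
By \eqref{exp}, $E_*=o(r^{-\a})$. The lower bound in \eqref{pl} follows for $\delta_0\le\gamma$, and Theorem~\ref{t:2} is proved.

\end{document}
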